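\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\V}{\mathcal V}
\newcommand{\Z}{\mathcal Z}
\newcommand{\one}{\mathbf1}
\newcommand{\kk}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Vect}{\mathrm{Vec}}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\FPdim}{FPdim}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
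\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\title{A Feit--Thompson theorem for fusion categories\\ and the parity of conjugacy-class dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $\C$ be a fusion category over $\kk$ of odd Frobenius--Perron dimension. We prove that $\C$ is solvable. In particular, every semisimple Hopf algebra of odd dimension greater than one has a nontrivial group-like element, and there is no nontrivial perfect modular category of odd dimension. We deduce that a weakly integral braided fusion category is solvable whenever all its conjugacy-class dimensions are odd. The main step shows that the Hodge structures on the conformal blocks of the Drinfeld center of $\C$ are trivial.
\end{abstract}

\section{Introduction}

Let $G$ be a finite group of odd order. The theorem of Feit and Thompson \cite{FT} asserts that $G$ is solvable. Equivalently, every nontrivial group of odd order has a nontrivial linear character. Theorem~\ref{thm:main} extends this from finite groups to all fusion categories.

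We work over $\kk$. Following Etingof, Nikshych and Ostrik \cite{ENO}, a fusion category is \emph{weakly group-theoretical} if its Morita class contains an iterated graded extension of $\Vect$ by finite groups. It is \emph{solvable} if these groups can be taken cyclic. The categories $\Rep(G)$ and $\Vect_G^\omega$ are solvable exactly when $G$ is.

\begin{theorem}[Odd order theorem]\label{thm:main}
Let $\C$ be a fusion category over $\kk$. If $\FPdim(\C)$ is an odd integer, then $\C$ is solvable.
\end{theorem}

No braiding or unitary structure is assumed. The proof uses \cite{FT} once, in its last step, and does not use the classification of finite simple groups.

\begin{corollary}[Invertible objects]\label{cor:hopf}
Every fusion category of odd dimension greater than one has a nontrivial invertible object. Every semisimple Hopf algebra over $\kk$ of odd dimension greater than one has a nontrivial group-like element and a nontrivial one-dimensional representation.
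\end{corollary}

The \emph{conjugacy classes} of a weakly integral braided fusion category are the simple summands of the canonical Lagrangian algebra in its center. Burciu \cite{Bu} studied the prime graph of their dimensions. He showed that for a nonsolvable category this graph is connected and has at least three vertices. We show that one vertex is always the prime $2$.

\begin{corollary}[Odd class dimensions]\label{cor:class}
Let $\C$ be a weakly integral braided fusion category over $\kk$. If every conjugacy class of $\C$ has odd dimension, then $\C$ is solvable.
\end{corollary}

Whether every weakly integral fusion category is weakly group-theoretical is \cite[Question~2]{ENO}. Theorem~\ref{thm:main} answers it in odd dimension. We do not settle the even case. The analogue of Burnside's $p^aq^b$ theorem is \cite[Theorem~1.6]{ENO}. The analogue of the Feit--Thompson theorem was considered by Natale and Plavnik \cite{NP} and is stated as a conjecture by Czenky and Plavnik \cite{CP}, who relate it to the nonexistence of perfect modular categories of odd dimension. Earlier results restrict the size or the factorization of the dimension, the dimensions of the simple objects, or the rank. For instance, Natale \cite{Na} proved solvability for nondegenerate braided categories of odd dimension less than $33075$, and low ranks are treated in \cite{BR,CP}.

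The difficulty is to find a group inside an odd-dimensional modular category. We find one through the braid group representations, in three steps.

First, Godfard \cite{G1,G2} proved that conformal blocks carry Hodge structures compatible with gluing. We prove that these are trivial for the center of an odd-dimensional category (Theorem~\ref{thm:hodge}). Such a center has no nontrivial self-dual simple object. This determines the graded traces of certain automorphisms of the curves $y^2=x(x^{2^j}-1)$, and these traces give congruences modulo every power of $2$ for the Hodge numbers. The Hodge numbers are organized in the ring of \cite{BFM,G1}, and the traces are graded versions of the indicators of \cite{NS}. It follows that all Galois conjugates of the braid representations are unitary.

Second, we show that the representations are bounded at every finite place, and hence finite (Theorem~\ref{thm:finite}). The use of symmetric differentials to prove boundedness goes back to \cite{GS,Ka}; see also \cite{BKT}.

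Third, we show that a simple pseudo-unitary modular category with finite braid images is pointed (Theorem~\ref{thm:simple}). The argument applies the commutator idea from the classical proof of Jordan's theorem to Brunnian braids. For comparison, Green and Nikshych \cite{GrN} proved that weakly group-theoretical braided categories have finite braid images, and Li and Ruan \cite{LR} deduced weak integrality from finiteness of braid images.

Section~\ref{sec:blocks} fixes the Hodge grading and defines graded traces. Sections~\ref{sec:hodge}, \ref{sec:finite} and~\ref{sec:simple} carry out the three steps. Section~\ref{sec:solvable} proves Theorem~\ref{thm:main} and its corollaries.

\section{Conformal blocks, Hodge gradings and graded traces}\label{sec:blocks}

We write $d(X)=\FPdim(X)$ and use the positive spherical structure on a pseudo-unitary category. The group of $n$-th roots of unity is $\mu_n$, and the pure braid group on $n$ strands is $PB_n$.

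In Sections~\ref{sec:blocks}--\ref{sec:finite}, $\Z$ is the Drinfeld center of a fusion category of odd dimension. Put $\Lambda=\Irr(\Z)$ and $D=\FPdim(\Z)$. We use the following known facts.
\begin{itemize}[leftmargin=*]
\item $\Z$ is modular of central charge $1$, and $D$ is odd \cite{Mu}.
\item $\Z$ is integral \cite[Corollary~3.11]{GN}.
\item The order $r$ of the twist divides $D^3$ \cite{Et}, so $r$ is odd.
\item The only self-dual simple object of $\Z$ is $\one$ \cite{NS,HR}.
\end{itemize}

\subsection{The Hodge grading}

We use the modular functor of $\Z$ \cite{BK,Tu} in the form given in \cite[Section~2]{G2}. For labels $a_1,\dots,a_n\in\Lambda$ it provides a flat bundle $\V_g(a_1,\dots,a_n)$ on a smooth proper stack $\overline{\mathcal M}_g^n(r)$. This stack is obtained from the moduli stack of stable pointed curves by extracting $r$-th roots of the local boundary branches and of the tangent lines at the markings. No further gerbe is needed, since the central charge is $1$.

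We write $\V(\Sigma)$ for the fiber at a labelled stable curve $\Sigma$. The bundles are compatible with permuting the markings and with forgetting a marking labelled $\one$. If $\Sigma$ is cut along a set of nodes into connected curves $\Sigma_v$, there is a gluing isomorphism
\begin{equation}\label{eq:gluing}
 \V(\Sigma)\simeq\bigoplus_{c}\ \bigotimes_v\V(\Sigma_v;c)\otimes\bigotimes_{\nu}\V_0(c_\nu,c_\nu^*)^\vee .
\end{equation}
Here $c$ assigns dual labels $c_\nu,c_\nu^*$ to the two branches of each cut node $\nu$. The monodromy of $\V_0(a_1,\dots,a_n)$ is the action of framed pure braids on $\Hom(\one,a_1\otimes\dots\otimes a_n)$.

Let $\Sigma^\dagger$ be the complex conjugate curve with all labels dualized. The cylinder over the underlying surface gives a flat perfect pairing
\begin{equation}\label{eq:pairing}
 \V(\Sigma)\otimes\V(\Sigma^\dagger)\longrightarrow\kk .
\end{equation}
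It is natural and symmetric, and it is compatible with \eqref{eq:gluing} up to a nonzero scalar on each summand \cite{BK,Tu}.

\begin{theorem}[Godfard \cite{G1}]\label{thm:godfard}
The bundles $\V_g(a_1,\dots,a_n)$ carry polarizable complex variations of Hodge structure $\bigoplus E^{p,q}$, with rational bidegrees, for which the gluing, forgetful and permutation isomorphisms are isomorphisms of variations. Shifting the bidegrees by $\sum_i\delta(a_i)$, where $\delta\colon\Lambda\to\mathbb Q^2$ and $\delta(\one)=0$, gives a transitive action on the set of such structures.
\end{theorem}

We call $(p-q)/2$ the \emph{degree} of $E^{p,q}$.

\begin{lemma}[Normalization]\label{lem:normal}
The Hodge structure can be chosen so that each line $\V_0(a,a^*)$ has degree zero and \eqref{eq:pairing} pairs only summands of equal degree.
\end{lemma}
\begin{proof}
A shift with $\delta(a)=\delta(a^*)$ achieves the first condition. Now use \eqref{eq:pairing} to give $E^{p,q}(\Sigma^\dagger)^\vee\subseteq\V(\Sigma)$ the bidegree $(-q,-p)$. This is the dual of a variation pulled back by an antiholomorphic map, so it defines a second Hodge structure on the modular functor. If $H$ is the original degree operator, call the new one $H^\dagger$. The operation $H\mapsto H^\dagger$ is a linear involution and preserves the first condition. By Theorem~\ref{thm:godfard}, $H^\dagger$ is a shift of $H$. Half of this shift gives the degree operator $(H+H^\dagger)/2$, which satisfies both conditions.
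\end{proof}

Fix this normalization. By \eqref{eq:gluing}, all degrees lie in $M^{-1}\mathbb Z$ for one integer $M$. We record the degree $j/M$ by the monomial $t^j$, and write $\dim_t$ for the graded dimension, with values in $A=\mathbb Z[t^{\pm1}]$. Put $N_{abc}=\dim_t\V_0(a,b,c)$. Lemma~\ref{lem:normal} gives
\begin{equation}\label{eq:Ndual}
 N_{abc}=N_{a^*b^*c^*}.
\end{equation}
Let $R$ be the free $A$-module on $\Lambda$ with product $ab=\sum_cN_{abc^*}\,c$, and let $\epsilon\colon R\to A$ be the coefficient of $\one$. By \eqref{eq:gluing}, $R$ is a commutative associative ring with unit $\one$, and
\begin{equation}\label{eq:ring}
 \epsilon(ab^*)=\delta_{a,b},\qquad
 \epsilon(a_1\cdots a_n)=\dim_t\V_0(a_1,\dots,a_n).
\end{equation}
At $t=1$ it is the Grothendieck ring of $\Z$.

\subsection{Graded traces}

Let $g$ be an automorphism of $2$-power order of a labelled stable curve $\Sigma$. It may permute the markings, but must preserve their labels. The group acting on $\V(\Sigma)$ is an extension of the automorphism group of $\Sigma$ by a power of $\mu_r$. As $r$ is odd, $g$ has a lift $\tilde g$ of the same order, and all such lifts are conjugate by Sylow's theorem. We may therefore define
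\[
 T(\Sigma,g)=\sum_j t^j\Tr\bigl(\tilde g\mid\V(\Sigma)_{j/M}\bigr).
\]
If $g$ has order $m$, its coefficients lie in $\mathbb Z[\mu_m]$. A bar will denote complex conjugation of the coefficients, with $t$ fixed.

\begin{lemma}[Properties of graded traces]\label{lem:trace}\leavevmode
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $T$ is constant in connected families of pairs $(\Sigma,g)$, and is unchanged by adding markings labelled $\one$.
\item Cut $\Sigma$ along a $g$-stable set of nodes. Then
\[
 T(\Sigma,g)=\sum_{c}\prod_vT\bigl((\Sigma_v;c),g^{l_v}\bigr)(t^{l_v}).
\]
Here $c$ runs over the $g$-invariant labellings of the branches, $v$ runs over representatives of the orbits of pieces, and $l_v$ is the orbit length.
\item $T(\Sigma,g^{-1})=T(\Sigma^\dagger,g)=\overline{T(\Sigma,g)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $U$ be a small deformation space of $\Sigma$. A chart $\tilde U$ of $\overline{\mathcal M}_g^n(r)$ is obtained by taking $r$-th roots of the node parameters. The fibers of $\tilde U\to U$ have odd cardinality, so the fixed locus of $\tilde g$ maps onto the fixed locus of $g$. On the former, $\tilde g$ is a finite-order automorphism of each Hodge bundle, and so has locally constant trace. Together with the forgetful isomorphism this gives (i).

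For (ii), choose the lift on the source of the gluing map. It permutes the summands of \eqref{eq:gluing}, and only invariant labellings contribute. The trace on an orbit of tensor factors is the trace of the return map on one factor, with degrees multiplied by the orbit length. The node factors have degree zero. If the return map of a node preserves its branches, it acts through $\mu_r$ and has $2$-power order, so it is trivial. If it exchanges the branches, the label is self-dual. The label is then $\one$, and the factor is again trivial.

Finally, (iii) follows from the finite order of $\tilde g$ and from Lemma~\ref{lem:normal}.
\end{proof}

\section{Hyperelliptic curves and the vanishing of Hodge degrees}\label{sec:hodge}

\subsection{A trace supported at the unit}

Let $m\ge8$ be a power of $2$ and put $h=m/2$. For a primitive $m$-th root of unity $\zeta$, consider the smooth projective curve and the automorphism
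\[
 \Sigma_m\colon\ y^2=x(x^h-1),\qquad g_\zeta(x,y)=(\zeta^2x,\zeta y).
\]
The points $0$ and $\infty$ are fixed. The automorphism $(x,y)\mapsto(1/x,\,iy/x^{h/2+1})$ exchanges them and conjugates $g_\zeta$ to $g_{-\zeta^{-1}}$. Thus $g_\zeta$ acts on the tangent lines at $0$ and $\infty$ by $\zeta$ and $-\zeta^{-1}$.

Let $b_\zeta(a)$ be the graded trace of $g_\zeta$ when $0$ is marked with the label $a$. If $\infty$ is marked instead, the trace is $b_{-\zeta^{-1}}(a)$.

\begin{proposition}\label{prop:b}
One has $b_\zeta(a)=0$ for $a\ne\one$, and $b_\zeta(\one)=b_{-\zeta^{-1}}(\one)\ne0$.
\end{proposition}
\begin{proof}
Consider the family
\[
 C_s\colon\ y^2=x(x^h-1)(x^h-s),
\]
with the automorphism $g$ given by the same formula as $g_\zeta$. We compute $T(C_s,g)$ in two stable limits.

The curve $C_1$ is rational with $h$ nodes. Its normalization has the coordinate $z=y/(x^h-1)$, on which $g$ acts by $\zeta$. The nodes identify $z$ with $-z$ for $z\in\mu_m$. The $m$ branches form one orbit, so an invariant labelling gives them all the same label. This label is self-dual and hence equals $\one$. Therefore $T(C_1,g)=1$.

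As $s\to\infty$, the curve degenerates to two copies of $\Sigma_m$, with the point $\infty$ of the first attached to the point $0$ of the second. Up to scaling, the coordinates are $(x,y)$ on the first copy and $(x,y/x^{h/2})$ on the second. So $g$ acts on them by $g_\zeta$ and $g_{-\zeta}$. Lemma~\ref{lem:trace} gives $\sum_ab_{-\zeta^{-1}}(a)b_{-\zeta}(a^*)=1$. Replacing $\zeta$ by $-\zeta$, we obtain
\[
 \sum_ab_{\zeta^{-1}}(a)\,b_\zeta(a^*)=1 .
\]
Now $g_{\zeta^{-1}}=g_\zeta^{-1}$, and the complex conjugate of $(\Sigma_m,g_\zeta)$ is $(\Sigma_m,g_{\zeta^{-1}})$. Lemma~\ref{lem:trace}(iii) thus gives $b_{\zeta^{-1}}(a)=\overline{b_\zeta(a)}=b_{\zeta^{-1}}(a^*)$. Consequently
\begin{equation}\label{eq:norm}
 b_\zeta(a)=b_\zeta(a^*),\qquad \sum_a\overline{b_\zeta(a)}\,b_\zeta(a)=1 .
\end{equation}

Let $j$ be the largest or the smallest exponent of $t$ occurring in any $b_\zeta(a)$. The coefficient of $t^{2j}$ in the sum \eqref{eq:norm} is positive, so $j=0$. Hence all $b_\zeta(a)$ lie in $\mathbb Z[\zeta]$. For nonzero $b\in\mathbb Z[\zeta]$, the mean of the Galois conjugates of $\bar bb$ is at least one. Averaging \eqref{eq:norm} over the Galois group shows that exactly one $b_\zeta(a)$ is nonzero. The corresponding $a$ is self-dual by \eqref{eq:norm}, so it is $\one$. Both $b_\zeta(\one)$ and $b_{-\zeta^{-1}}(\one)$ equal the trace of $g_\zeta$ on the unmarked curve.
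\end{proof}

\subsection{Congruences for Hodge numbers}

Let $\phi$ be the endomorphism of $A$ with $\phi(t)=t^2$.

\begin{proposition}[Frobenius congruence]\label{prop:congruence}
Let $x=\sum_ax_a(t)\,a\in R$, where the $x_a$ have nonnegative coefficients. For every power $n\ge8$ of $2$,
\begin{equation}\label{eq:congruence}
 \epsilon(x^n)\equiv\phi\bigl(\epsilon(x^{n/2})\bigr)\pmod{\tfrac n2A}.
\end{equation}
\end{proposition}
\begin{proof}
Let $\zeta\in\mu_n$ have order $m$, and put $l=n/m$. For $\mathbf a\in\Lambda^l$, let $f_\zeta(\mathbf a)$ be the graded trace of $z\mapsto\zeta z$ on $\PP^1$ with $l$ free orbits marked and labelled $a_1,\dots,a_l$. It does not depend on the positions of the orbits.

If $m\ge8$, mark $l$ free orbits of $g_\zeta$ on $\Sigma_m$ with these labels. When they all tend to $0$, a projective line carrying them splits off, and $g_\zeta$ acts on it by $\zeta$. By Lemma~\ref{lem:trace} and Proposition~\ref{prop:b}, the trace is $b_\zeta(\one)f_\zeta(\mathbf a)$. When they all tend to $\infty$, it is $b_{-\zeta^{-1}}(\one)f_{-\zeta^{-1}}(\mathbf a)$. The space of positions is connected, so
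\begin{equation}\label{eq:flip}
 f_\zeta(\mathbf a)=f_{-\zeta^{-1}}(\mathbf a)\qquad(m\ge8).
\end{equation}

If $\zeta=-1$, let all orbits tend to $\{1,-1\}$, keeping auxiliary markings labelled $\one$ at $0$ and $\infty$. Two projective lines split off and are exchanged. For an invariant labelling the central line carries $\V_0(c,c)$, which vanishes unless $c=\one$. Thus
\begin{equation}\label{eq:half}
 f_{-1}(\mathbf a)=\phi\bigl(\epsilon(a_1\cdots a_{n/2})\bigr).
\end{equation}

Choose graded vector spaces $L_a$ of graded dimension $x_a$. Mark $\mu_n\subset\PP^1$ and form
\[
 \bigoplus_{\lambda\colon\mu_n\to\Lambda}\ \V(\PP^1;\lambda)\otimes\bigotimes_{\xi\in\mu_n}L_{\lambda(\xi)}.
\]
A lift of order $n$ of a generating rotation makes this a graded representation of $\mu_n$. Its graded character is
\[
 F(\zeta)=\sum_{\mathbf a\in\Lambda^l}f_\zeta(\mathbf a)\prod_ix_{a_i}(t^m).
\]
By \eqref{eq:ring} and \eqref{eq:half}, the two sides of \eqref{eq:congruence} are $F(1)$ and $F(-1)$. Orthogonality of characters gives
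\[
 \sum_{\zeta\in\mu_n}(\zeta+\zeta^{-1})F(\zeta)\in nA .
\]
The terms with $\zeta=\pm i$ vanish. By \eqref{eq:flip}, the terms of order at least eight cancel in pairs $\{\zeta,-\zeta^{-1}\}$. What remains is $2(F(1)-F(-1))\in nA$.
\end{proof}

\begin{theorem}[Vanishing of the Hodge degrees]\label{thm:hodge}
Let $\Z$ be the center of a fusion category of odd dimension. All its conformal blocks are concentrated in degree zero. In particular, each representation of $PB_n$ on $\Hom(c,a_1\otimes\dots\otimes a_n)$ preserves a positive definite Hermitian form.
\end{theorem}
\begin{proof}
Put $\kappa=\sum_aaa^*\in R$. By \eqref{eq:ring}, the trace of multiplication by $y\in R$ is $\Tr(y)=\epsilon(\kappa y)$. Hence the discriminant of $R$ is $\pm\det\kappa$. At $t=1$ the eigenvalues of $\kappa$ are the formal codegrees $D/d(a)^2$, which are odd integers. So $\det\kappa\notin2A$.

Let $W$ be the ring of Witt vectors of an algebraic closure of $\mathbb F_2(t)$. Embed $A$ in $W$ by sending $t$ to its Teichm\"uller representative. The Frobenius of $W$ extends $\phi$, and we denote it by the same letter. Since $\det\kappa$ is a unit of $W$, the algebra $R\otimes_AW$ is \'etale, hence a product of copies of $W$. Let $\chi_\gamma$ be the projections to the factors. Then
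\[
 \epsilon=\sum_\gamma w_\gamma\chi_\gamma,\qquad w_\gamma=\chi_\gamma(\kappa)^{-1}.
\]

The \'etale algebra $R\otimes_A\mathbb F_2(t)$ over an infinite field has a primitive element. Clear its denominators and lift it to an element $x\in R$ with nonnegative coefficients. The numbers $\lambda_\gamma=\chi_\gamma(x)$ are then distinct modulo $2$. From $\phi(\lambda_\gamma)\equiv\lambda_\gamma^2\pmod2$ we get $\phi(\lambda_\gamma)^{n/2}\equiv\lambda_\gamma^n\pmod n$ for every power $n\ge2$ of $2$. Proposition~\ref{prop:congruence}, applied to $x^j$, now gives
\[
 \sum_\gamma\bigl(w_\gamma-\phi(w_\gamma)\bigr)(\lambda_\gamma^n)^j\equiv0\pmod{\tfrac n2W},
 \qquad 0\le j<|\Lambda|.
\]
The Vandermonde determinant of the $\lambda_\gamma^n$ is a unit. Thus $w_\gamma\equiv\phi(w_\gamma)$ modulo every power of $2$, and $w_\gamma=\phi(w_\gamma)$.

It follows that the Laurent polynomial $\Tr(\kappa)=\sum_\gamma w_\gamma^{-1}$ is fixed by $t\mapsto t^2$, so it is constant. On the other hand, \eqref{eq:Ndual} gives
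\[
 \Tr(\kappa)=\sum_{a,b}\epsilon(ab\,a^*b^*)=\sum_{a,b,c}N_{abc}(t)^2 .
\]
The $N_{abc}$ have nonnegative coefficients, so each of them is constant. By \eqref{eq:gluing}, all blocks have degree zero. A polarization of a variation with a single Hodge type is a definite flat Hermitian form, which proves the last assertion.
\end{proof}

\begin{remark}
For the Yang--Lee category the block $\V_0(X,X,X,X)$ has two Hodge types \cite{G1}. Its noninvertible simple object $X$ is self-dual. The label $X$ would therefore contribute at the nodal curve $C_1$, and the right side of \eqref{eq:norm} would no longer be forced to equal one.
\end{remark}

\section{Symmetric differentials and finiteness of braid images}\label{sec:finite}

We use the following consequence of the theory of harmonic maps to buildings \cite{GS,Ka,Ey}; see also \cite{BBT}.

\begin{theorem}[Gromov--Schoen, Katzarkov, Eyssidieux]\label{thm:GS}
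Let $V$ be a semisimple local system of rank $m$ on a smooth complex projective variety $U$, with coefficients in a non-archimedean local field. There are sections $s_k(V)\in H^0(U,\Sym^k\Omega^1_U)$, for $k\ge1$, with the following properties.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item Locally on a dense open set, $s_k(V)=\eta_1^k+\dots+\eta_m^k$ for holomorphic $1$-forms $\eta_i$ independent of $k$.
\item They depend only on the isomorphism class of $V$, are additive in direct sums, and commute with pullback by morphisms of smooth varieties.
\item If they all vanish, then the monodromy group of $V$ is bounded.
\end{enumerate}
\end{theorem}

The $\eta_i$ are the holomorphic differentials of the apartment coordinates of an equivariant pluriharmonic map to the building of $GL_m$. Property (ii) includes morphisms into the singular set of this map. Indeed, suppose a holomorphic disc is a limit of discs meeting the regular set. By lower semicontinuity of length, the real parts of its forms are majorized by the limits of the $\operatorname{Re}\eta_i$. Continuity of the energy of harmonic maps then forces equality.

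The theorem extends to smooth quasi-projective $U$ when the coefficient field has characteristic zero and the monodromy around every meromorphic punctured disc in $U$ has finite order. To see this, use Selberg's lemma to pass to a finite \'etale Galois cover with torsion-free monodromy group. The local system extends to a smooth compactification of the cover. By (ii), the resulting sections descend to $U$ and retain properties (i)--(iii).

\begin{theorem}[Finite braid images]\label{thm:finite}
Let $\Z$ be the center of a fusion category of odd dimension. Then $PB_n$ acts with finite image on every tensor product of $n$ objects of $\Z$.
\end{theorem}
\begin{proof}
The category $\Z$ has a split form over a number field $K$ \cite[Theorem~2.31]{ENO0}. Put $O=\bigoplus_aa^{\oplus d(a)}$, so that $O\otimes O\simeq O^{\oplus D}$. It suffices to treat the representations
\[
 V_n=\Hom(O,O^{\otimes(n+1)}),\qquad n\ge1,
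\]
of $PB_{n+1}$. We regard $V_n$ as a local system on the space of distinct points $z_0,\dots,z_n\in\kk$. Its isomorphism class is invariant under permutations of the points and under affine transformations of $\kk$. By Theorem~\ref{thm:hodge} it is unitary, so all its pullbacks are semisimple. The monodromy around a meromorphic punctured disc is a product of commuting Dehn twists, and has order dividing $r$. We may therefore form $s_k(V_n)$ at any finite place of $K$.

Fix such a place and fix $k\ge1$. By affine invariance, the coefficient of $dz_0^k$ in $D^{-n}s_k(V_n)$ is a function
\[
 Q_n(y_1,\dots,y_n),\qquad y_j=(z_j-z_0)^{-1}.
\]
It is symmetric and homogeneous of degree $k$. It is holomorphic where the $y_j$ are nonzero and distinct.

After the substitution $z_2=z_1+w^r$, the local system extends across $w=0$. Its restriction to $w=0$ is obtained by joining two strands into one strand labelled $O\otimes O$, so it is $V_{n-1}^{\oplus D}$. By Theorem~\ref{thm:GS}(ii), $Q_n$ extends across the general point of $y_1=y_2$, and
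\begin{equation}\label{eq:collide}
 Q_n(y_1,y_1,y_3,\dots,y_n)=Q_{n-1}(y_1,y_3,\dots,y_n).
\end{equation}
The substitution $z_1=w^{-r}$ shows in the same way that $Q_n$ extends across the general point of $y_1=0$. By Hartogs' theorem, $Q_n$ is a polynomial of degree at most $k$.

Fix $l\ge2$, points $y_1,\dots,y_l$, and $n\ge l+k$. For nonnegative integers $m_1,\dots,m_l$ with sum $n$, evaluate $Q_n$ at the tuple in which $y_i$ is repeated $m_i$ times. Writing $Q_n$ in power sums shows that the value is a polynomial of degree at most $k$ in the $m_i$. By \eqref{eq:collide}, it equals $Q_l(y_1,\dots,y_l)$ whenever all $m_i\ge1$. These are the lattice points of a simplex of side $n-l\ge k$, so the polynomial is constant on the hyperplane $\sum m_i=n$. Taking $m_1=n$, and then $m_2=n$, we find
\[
 Q_l(y_1,\dots,y_l)=Q_1(y_1)=Q_1(y_2).
\]
Since $Q_1$ is homogeneous of positive degree, all $Q_l$ vanish.

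Thus $\sum_i\eta_i(\partial/\partial z_0)^k=0$ for every $k$, and so each $\eta_i(\partial/\partial z_0)$ vanishes. By symmetry in $z_0,\dots,z_n$, every $\eta_i$ is zero. Hence $V_n$ is bounded at every finite place, and its character takes values in the ring of integers of $K$.

Every Galois conjugate of $\Z$ is again the center of a fusion category of odd dimension. By Theorem~\ref{thm:hodge}, all conjugates of the character values are bounded by $\dim V_n$. The character therefore takes finitely many values. A semisimple complex linear group with this property is finite, by Burnside's theorem.
\end{proof}

\section{Brunnian braids in a simple modular category}\label{sec:simple}

\begin{theorem}[Simple categories with finite braid images]\label{thm:simple}
Let $\D$ be a pseudo-unitary modular category whose only fusion subcategories are $\Vect$ and $\D$. If the pure braid groups act with finite image on all tensor products of objects of $\D$, then $\D$ is pointed.
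\end{theorem}

Throughout this section we suppose that $\D$ is a counterexample. Then $\D$ has no nontrivial invertible object. Let $S_{e,f}$ be the trace of the monodromy $c_{f,e}c_{e,f}$. For nontrivial simple objects $e,f$ we have
\begin{equation}\label{eq:strict}
 |S_{e,f}|<d(e)d(f).
\end{equation}
Indeed, equality would make the monodromy scalar, by the balancing formula. Then $e\otimes e^*$ would centralize $f$ \cite[Proposition~3.22]{DGNO}. But $e\otimes e^*$ generates $\D$, and $\D$ is nondegenerate.

Fix a simple object $X\ne\one$ and put $d=d(X)>1$. We write $\tau$ for the categorical trace normalized by $\tau(1)=1$, and $\tr_Z$ for the partial trace over an outer tensor factor $Z$. For a morphism $a$, put $\rk a=d(\operatorname{im}a)$. This rank is subadditive and does not increase under composition. Since $\tr_Za$ factors through the tensor product of $\operatorname{im}a$ and $Z^*$, we also have
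\begin{equation}\label{eq:rank}
 \rk(\tr_Za)\le d(Z)\rk a .
\end{equation}
In any pure braid group, let $F_i$ be the normal subgroup of braids that become trivial when the $i$-th strand is deleted.

\subsection{The support of the Brunnian subgroup}

\begin{lemma}[Moving one strand]\label{lem:strand}
Let $Y=y_1\otimes\dots\otimes y_l$, where the $y_j$ are simple and $y_i\ne\one$. Let $F_i\subseteq PB_{l+1}$ act on $Y\otimes X$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item If $a\in\End(Y)$ and $a\otimes1$ commutes with each element of $F_i$ up to a root of unity, then $a$ is scalar.
\item If $Y_0\subseteq Y$ and $Y_0\otimes X$ is stable under $F_i$, then $Y_0=0$ or $Y_0=Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $b\in F_i$ define an operator on $\End(Y)$ by $\Phi_b(a)=d^{-1}\tr_X\bigl(b(a\otimes1)b^{-1}\bigr)$. We claim that the closed semigroup generated by the $\Phi_b$ contains the map $a\mapsto\tau(a)1$. This proves (i), since there $a$ is an eigenvector of every $\Phi_b$ with eigenvalue of modulus one. It also proves (ii), since there the $\Phi_b$ preserve the affine space of idempotents with image $Y_0$.

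Let $y$ and $z\ne\one$ be simple, let $Y'$ be any object, and put $\beta=1_{Y'}\otimes c_{z,y}c_{y,z}$. Consider the operator $a\mapsto d(z)^{-1}\tr_z\bigl(\beta(a\otimes1)\beta^{-1}\bigr)$ on
\[
 \End(Y'\otimes y)=\bigoplus_{f\in\Irr(\D)}\Hom(Y',Y'\otimes f)\otimes\Hom(f\otimes y,y).
\]
By naturality of the braiding, it places a loop labelled $z$ around the strand $f$. It therefore acts on the $f$-summand by $S_{f,z}/(d(f)d(z))$. By \eqref{eq:strict}, its powers converge to the projection onto the summand $f=\one$. This projection is the normalized partial trace $a\mapsto d(y)^{-1}\tr_y(a)\otimes1_y$.

After conjugating by a braid we may assume $i=l$. Taking $y=y_l$ and $z=X$ puts the normalized partial trace over $y_l$ in the semigroup. Next let $a$ act only on $y_1,\dots,y_j$, where $j<l$. Let $b\in F_l$ carry $y_l$ over the intervening strands and once around $y_j$. On such $a$, the operator $\Phi_b$ followed by the normalized partial trace over $y_l$ is the operator above with $y=y_j$ and $z=y_l$. Taking limits of powers for $j=l-1,\dots,1$ in turn proves the claim.
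\end{proof}

Let $e_1,\dots,e_k$ be simple and put $E=e_1\otimes\dots\otimes e_k$. In $X^{\otimes m}\otimes E\otimes X^{\otimes n}$, call the strands $e_i$ \emph{marked}. The \emph{Brunnian subgroup} of $PB_{m+k+n}$ consists of the braids that become trivial when any one marked strand is deleted. It is normal and has finite image. Let $P_{m,n}$ be the idempotent obtained by averaging this image. If some $e_i=\one$, then $P_{m,n}=1$.

\begin{proposition}[Full support]\label{prop:support}
If all $e_i\ne\one$, then $\tau(P_{0,n})\to0$ as $n\to\infty$.
\end{proposition}
\begin{proof}
We first construct a Brunnian braid that acts nontrivially. By \eqref{eq:strict}, some element of $F_1$ acts by a nonscalar. Suppose that $a\in F_1\cap\dots\cap F_{i-1}$ acts by a nonscalar. Add one more strand $X$. By Lemma~\ref{lem:strand}(i), there is $b\in F_i$ such that the commutator of $a$ and $b$ is nonscalar. This commutator lies in $F_1\cap\dots\cap F_i$. By induction, $P_{0,n}\ne1$ for some $n$.

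The braiding conjugates $P_{m,n}$ to $P_{0,m+n}$. Each of $P_{m,0}\otimes1$ and $1\otimes P_{0,n}$ is the average over a subgroup of the group that defines $P_{m,n}$. Hence $\tau(P_{0,n})$ decreases with $n$. For fixed $m$, the idempotent $1\otimes P_{0,n}-P_{m,n}$ thus has rank $o(d^n)$, and so
\begin{equation}\label{eq:small}
 \rk\bigl((1-P_{m,0}\otimes1)(1\otimes P_{0,n})\bigr)=o(d^n).
\end{equation}

The left partial traces $\tr_{X^{\otimes m}}\bigl(a(1-P_{m,0})\bigr)$, for all $m$ and all $a\in\End(X^{\otimes m}\otimes E)$, span a left ideal of $\End(E)$. Write it as $\End(E)(1-z)$ with $z$ idempotent. Nondegeneracy of the trace gives $(1-P_{m,0})(1\otimes z)=0$ for all $m$. Since $1-z$ lies in the ideal, \eqref{eq:rank} and \eqref{eq:small} apply to it. Suppressing identity factors, we obtain
\begin{equation}\label{eq:z}
 P_{0,n}z=z,\qquad \rk\bigl((1-z)P_{0,n}\bigr)=o(d^n).
\end{equation}

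Any $b\in PB_{k+1}$ commutes with $P_{0,n}$ for $n\ge1$. So $(1-z)bz=(1-z)P_{0,n}bz$ has rank $o(d^n)$ on $E\otimes X^{\otimes n}$. This rank is $d^{n-1}$ times its rank on $E\otimes X$, so $(1-z)bz=0$. Lemma~\ref{lem:strand}(ii) gives $z=0$ or $z=1$. The first paragraph and \eqref{eq:z} exclude $z=1$. Hence $z=0$, and \eqref{eq:z} proves the assertion.
\end{proof}

\subsection{An inequality for finite groups}

Choose a number field $K\subset\kk$ over which $\D$ has a split form, and put $\nu=[K:\mathbb Q]$. Let $G\subseteq\Aut(Y)$ be the image of a pure braid group. Its linear span is a $C^*$-algebra with $g^*=g^{-1}$, on which $\tau$ is a faithful positive trace. Write $\|a\|$ for the operator norm and $\|a\|_2=\tau(a^*a)^{1/2}$.

\begin{lemma}[Angles between supports]\label{lem:angles}
There is a constant $c>0$, depending only on $\nu$, with the following property. Let $H,H'$ be subgroups of $G$ with averaging idempotents $1-p$ and $1-q$. Then
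\[
 \tau\bigl((pqp)^2\bigr)\ge c\,\tau(pqp).
\]
\end{lemma}
\begin{proof}
Put $\delta=4^{-\nu}$. Let $\xi\ne1$ be a root of unity with $m$ conjugates over $K$. At least half of them have distance at least $\delta$ from $1$. Otherwise the norm of $1-\xi$ from $K(\xi)$ to $\mathbb Q$ would have absolute value less than $2^{\nu m}\delta^{m/2}=1$.

For $g,h\in G$ we have $|gh-hg|=|w-1|$ with $w=g^{-1}h^{-1}gh$. The characteristic polynomial of $w$ on each space $\Hom(f,Y)$ has coefficients in $K$. If $\Pi$ is the spectral projection of $|w-1|$ for $[\delta,2]$, it follows that $\|gh-hg\|_2^2\le8\tau(\Pi)$. Suppose that $gh-hg=A_1+B_1$ with $\|A_1\|\le\delta/2$. Then $\|B_1\Pi\|_2\ge(\delta/2)\tau(\Pi)^{1/2}$, and therefore
\begin{equation}\label{eq:gap}
 \|gh-hg\|_2\le6\delta^{-1}\|B_1\|_2 .
\end{equation}

Put $\eta=\delta/16$. Let $B$ be the product of the spectral projection of $pqp$ for $(\eta^2,1]$ with $pq$, and let $A_0=pq-B$. Then
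\begin{equation}\label{eq:AB}
 \|A_0\|\le\eta,\qquad B=pBq,\qquad \|B\|_2^2\le\eta^{-2}\tau\bigl((pqp)^2\bigr).
\end{equation}
Take $g\in H$ and $h\in H'$ independent and uniformly distributed. Put $u=g-1=pu=up$ and $v=h-1=qv=vq$. The means of $u^*u$ and $uu^*$ equal $2p$, and those of $v^*v$ and $vv^*$ equal $2q$. For an expression $a$ in $g$ and $h$, let $\langle a\rangle$ be the root mean square of $\|a\|_2$.

We have $gh-hg=uv-vu=A_1+B_1$, where
\[
 A_1=uA_0v-vA_0^*u,\qquad B_1=uBv-vB^*u .
\]
Here $\|A_1\|\le8\eta=\delta/2$ and $\langle B_1\rangle\le4\|B\|_2$. So \eqref{eq:gap} gives $\langle uv-vu\rangle\le24\delta^{-1}\|B\|_2$. On the other hand,
\[
 vu=-(1-p)(uv-vu)+A_0vu+Bvu ,
\]
and $\langle vu\rangle=2\tau(pqp)^{1/2}$. Hence
\[
 2(1-\eta)\,\tau(pqp)^{1/2}\le(24\delta^{-1}+4)\|B\|_2 .
\]
The last inequality in \eqref{eq:AB} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
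In $\End(X\otimes X^*\otimes X)$, let $\pi_1$ and $\pi_2$ be the idempotents projecting the first two and the last two factors onto $\one$. They satisfy $\pi_1\pi_2\pi_1=d^{-2}\pi_1$, $\pi_2\pi_1\pi_2=d^{-2}\pi_2$ and $\tau(\pi_i)=d^{-2}$. It follows that
\[
 \sigma=(1-\pi_1)(1-\pi_2)(1-\pi_1)
\]
is diagonalizable with eigenvalues $1$, $d^{-2}$ and $0$, of $\tau$-weights $1-2d^{-2}$, $d^{-2}$ and $d^{-2}$. In particular $0<\tau(\sigma^2)<\tau(\sigma)$.

Fix $k$. Let $G_n$ be the image of $PB_{3k+n}$ on $(X\otimes X^*\otimes X)^{\otimes k}\otimes X^{\otimes n}$. Regard the first two strands of each triple as one marked strand, and let $H_n\subseteq G_n$ be the image of the resulting Brunnian subgroup. Define $H_n'$ in the same way from the last two strands of each triple. Let $1-p_n$ and $1-q_n$ be the averaging idempotents of $H_n$ and $H_n'$.

Decompose the marked strands into simple objects and braid them to the left. Proposition~\ref{prop:support} shows that
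\[
 p_n-(1-\pi_1)^{\otimes k}\otimes1\qquad\text{and}\qquad q_n-(1-\pi_2)^{\otimes k}\otimes1
\]
have rank $o(d^n)$. So does $p_nq_np_n-\sigma^{\otimes k}\otimes1$. Thus, for each eigenvalue of $\sigma^{\otimes k}$, the weight of the corresponding eigenspace of $p_nq_np_n$ converges to its weight for $\sigma^{\otimes k}$. These limiting weights sum to one, and $0\le p_nq_np_n\le1$. Therefore $\tau((p_nq_np_n)^j)\to\tau(\sigma^j)^k$ for $j=1,2$.

Lemma~\ref{lem:angles} now gives $\tau(\sigma^2)^k\ge c\,\tau(\sigma)^k$, with $c$ independent of $k$. This is false for large $k$.
\end{proof}

\section{Solvability and odd class dimensions}\label{sec:solvable}

We use \cite[Proposition~4.5]{ENO}. Solvability passes to fusion subcategories, Deligne products and Morita equivalent categories. It is preserved by extensions and equivariantizations by solvable groups. Braided pointed categories are solvable, and every solvable category other than $\Vect$ has a nontrivial invertible object.

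\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first show by induction on the dimension that every nondegenerate braided fusion category $\B$ of odd dimension is solvable. Suppose $\B\ne\Vect$, and choose a minimal fusion subcategory $\D\ne\Vect$. Its dimension is odd. By minimality, its M\"uger center is $\Vect$ or $\D$.

In the first case $\D$ is modular. It embeds as a braided subcategory in its own center, so it has finite braid images by Theorem~\ref{thm:finite}. By Theorem~\ref{thm:simple} it is pointed. Moreover $\B\simeq\D\boxtimes\D'$, where the centralizer $\D'$ is nondegenerate of smaller odd dimension \cite[Theorem~3.13]{DGNO}. Thus $\B$ is solvable.

In the second case $\D$ is symmetric of odd dimension. By Deligne's theorem it is Tannakian, say $\D\simeq\Rep(G)$ with $G\ne1$ of odd order. The group $G$ is solvable by \cite{FT}. The de-equivariantization $\B_G$ is a $G$-extension of a nondegenerate braided category of dimension $\FPdim(\B)/|G|^2$ \cite[Section~4.4]{DGNO}. That category is solvable by induction. Hence $\B_G$ and $\B\simeq(\B_G)^G$ are solvable.

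Now let $\C$ be any fusion category of odd dimension. Its center is nondegenerate of dimension $\FPdim(\C)^2$, so it is solvable. The center is Morita equivalent to $\C\boxtimes\C^{\mathrm{op}}$, which contains $\C$. Therefore $\C$ is solvable.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hopf}]
The first assertion follows from Theorem~\ref{thm:main} and \cite[Proposition~4.5]{ENO}. For a Hopf algebra $H$, apply it to $\Rep(H^*)$ and $\Rep(H)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:class}]
If $\FPdim(\C)$ is odd, apply Theorem~\ref{thm:main}. Otherwise apply Burciu's class It\^o--Michler theorem \cite[Theorem~1.1]{Bu} with $p=2$. It gives $\C\simeq\mathcal P\boxtimes\B$, where $\mathcal P$ is braided pointed and $\B$ has odd dimension. Both factors are solvable, and so is $\C$.
\end{proof}

\end{document}
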